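\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The fat minor conjecture holds up to a subpolynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite graph $H$, we show that a connected graph on $n$ vertices
with no $K$-fat $H$ minor is quasi-isometric, with constants $Kn^{o(1)}$, to a
graph with no $H$ minor. It is known that the constants cannot be independent
of $n$. The proof rests on a Helly-type theorem for graph minors.
\end{abstract}
\maketitle

\section{Introduction}

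A finite graph $H$ is a \emph{$K$-fat minor} of a graph or a geodesic space if
there are path-connected subsets $B_o$, one for each vertex and each edge $o$
of $H$, such that $B_v$ meets $B_e$ when $v$ is an end of $e$, and any other
two of these sets are at distance at least $K$. Fat minors are the natural
obstructions to being quasi-isometric to a graph with no $H$ minor.

Fujiwara and Papasoglu \cite{FP} proved that a geodesic space with no fat theta
curve is quasi-isometric to a cactus. They presented this as the case
$H=K_{2,3}$ of the \emph{fat minor conjecture} of Georgakopoulos and Papasoglu
\cite{GP}: a graph with no $K$-fat $H$ minor should be quasi-isometric to a
graph with no $H$ minor, with constants depending only on $H$ and $K$. This
would have carried the whole theory of graph minors over to coarse geometry.
The conjecture is false \cite{DHIM}, even if one only asks the target to
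exclude some larger minor \cite{AD}.

The counterexamples leave open how badly it fails. In this paper we show that
for every $H$ it fails by less than any power of the size of the graph.

\subsection{Main results}

Graphs are finite and simple. Throughout, $\cH$ is a non-empty finite set of
non-empty graphs, and a graph is \emph{$\cH$-free} if it has no minor in $\cH$.

\begin{Thm}\label{main}
For every $\cH$ and $\eps>0$ there is $C$ with the following property. Let $K$
be a positive integer, and let $G$ be a connected graph on $n$ vertices with no
$K$-fat minor in $\cH$. Then there are an $\cH$-free graph $Q$ and a map
$f:V(G)\to V(Q)$ such that every vertex of $Q$ is within distance $C$ of the
image of $f$, and for all $x,y$,
$$\frac{d_G(x,y)}{CKn^{\eps}}-1\ \le\ d_Q(f(x),f(y))\ \le\
C\left\lceil\frac{d_G(x,y)}{K}\right\rceil .$$
\end{Thm}

The target excludes the same minors as in the hypothesis, and there is no
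assumption on $\cH$ or on the degrees of $G$. With $K=2$, the theorem covers
all graphs with no induced $H$ minor.

For geodesic spaces, a covering number takes the place of $n$.

\begin{Cor}\label{spaces}
For every $\cH$ and $\eps>0$ there is $C$ with the following property. If a
geodesic space is covered by $n$ balls of radius $K>0$ and has no $K$-fat minor
in $\cH$, then it is $(Cn^\eps,CKn^\eps)$-quasi-isometric to an $\cH$-free
graph whose edges have length $K$.
\end{Cor}

By the graph minor theorem \cite{RS20}, Theorem \ref{main} applies to every
non-trivial proper minor-closed class $\cC$, for instance to the graphs that
embed in a given surface. It gives an approximate min-max formula. The
\emph{$\cC$-width} $w_\cC(G)$ is the least $D$ for which there are $Q\in\cC$
and connected sets $R_x\subseteq V(Q)$, $x\in V(G)$, such that $R_x$ meets
$R_y$ when $x,y$ are adjacent and misses it when $d(x,y)>D$. This is a form of
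Uryson width with targets in $\cC$. Let $\kappa_\cC(G)$ be the largest integer
$K\ge1$ such that $G$ has a $K$-fat minor outside $\cC$, or $0$ if there is
none.

\begin{Cor}\label{width}
For fixed $\cC$ and all connected graphs $G$ on $n$ vertices,
$$\kappa_\cC(G)\ \le\ w_\cC(G)\ \le\ n^{o(1)}\,(\kappa_\cC(G)+1).$$
\end{Cor}

By \cite{DHIM}, the factor $n^{o(1)}$ cannot be replaced by a constant. Our
proof uses well-quasi-ordering and gives no explicit rate. We do not know
whether a power of $\log n$ suffices for every $\cH$.

\subsection{Background}

The conjecture holds in its original form for some special $H$. These include
$K_3$ \cite{Ma,GP}, stars \cite{GP}, $K_{2,3}$ \cite{CDNRV,FP}, $K_4$
\cite{AJKW}, $K_{2,t}$ \cite{ADG1}, and disjoint unions of cycles \cite{ABBD}.
It fails already for $K_6$ and for $K_{2,2,2}$ \cite{ADG2}. The counterexamples
are built from the graphs of Nguyen, Scott and Seymour \cite{NSS}.

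For general $H$, Davies, Hickingbotham, Illingworth and McCarty \cite{DHIM}
obtained a quasi-isometry to a graph with no $3$-fat $H$ minor. Such a graph
may still have every graph as a minor. More recently, several consequences of
the conjecture have been proved directly: balanced separators covered by
$O(n^{1/2+\eps})$ balls \cite{BLPP}, a metric form of uniform quasi-wideness
\cite{FLMPP}, and bounded Assouad--Nagata dimension \cite{HIMW}. These results
do not produce a minor-free graph. Such a graph is produced for string graphs,
which are quasi-isometric to planar graphs by work of Davies \cite{Da} and of
Chang, Conroy, Tan and Zheng \cite{CCTZ}. In that case a planar representation
is given at the start.

\subsection{A Helly-type theorem}

Suppose that many long paths end at nearby points of $G$. Their ends may be
interleaved at a small scale, and this may create minors that are not fat. To
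remove these minors we must move the ends, and in general there is no drawing
to tell us how. The next theorem says that it is enough to do so for a small
set of paths.

Let $Z$ be an independent set in a graph $S$. A \emph{$Z$-edge} is an edge with
an end in $Z$. A \emph{$J$-context} consists of a graph $R$ disjoint from
$S-Z$, and for each $z\in Z$ a non-empty list of at most $J$ vertices of $R$.
To \emph{place} a $Z$-edge $vz$ is to replace it by an edge from $v$ to a
vertex in the list of $z$. A set of $Z$-edges is \emph{placeable} if its
members can be placed so that, together with $S-Z$ and $R$, they form an
$\cH$-free graph.

\begin{Thm}\label{helly}
For all $\cH$, $t$ and $J$ there is $C_0$ with the following property. If $Z$
is an independent set in a graph $S$ with no $K_t$ minor, then there is a set
$T$ of at most $C_0|Z|$ $Z$-edges such that, in every $J$-context in which $T$
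is placeable, the set of all $Z$-edges is placeable.
\end{Thm}

It matters that $T$ is chosen before the context, and that its size is linear
in $|Z|$.

We outline the proof of Theorem \ref{main}. We first pass from fat minors to
induced minors. We then keep track of a set $X$ of vertices outside which there
is no difference between minors and induced minors. We divide $X$ into cells of
small diameter, and use Theorem \ref{helly} to discard most edges leaving $X$.
A minimal subgraph connecting what is left consists mostly of long bare paths,
and these can be removed from $X$. So $X$ shrinks by a power of $n$, and after
boundedly many rounds it is empty and the graph is $\cH$-free. We then undo the
rounds, using Theorem \ref{helly} to put the discarded edges back.

Several of the tools are borrowed. Our partitions come from the exponential
shifts of Miller, Peng and Xu \cite{MPX}, whose sparsity was studied by Filtser
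\cite{Fi}. Contracting clusters and then passing to a sparse induced subgraph
is an idea of Korhonen \cite{Ko}. The proof of Theorem \ref{helly} adapts
protrusion replacement \cite{BFLPST,FLST} and the irrelevant vertex method of
Robertson and Seymour \cite{RS13}. The new difficulty there is that the graph
in which we reroute a minor depends on a placement not known in advance.

We prove Theorem \ref{main} and its corollaries in Section \ref{sec-main}, and
Theorem \ref{helly} in Section \ref{sec-helly}.

\section{Graphs quasi-isometric to minor-free graphs}\label{sec-main}

An \emph{induced minor} is obtained by deleting vertices and contracting edges.
We write $H^{(1)}$ for $H$ with every edge subdivided once. If $H$ is a minor
of $S$, then $H^{(1)}$ is an induced minor of $S^{(1)}$. Connected sets are
non-empty. When we say that $n$ is large, the threshold depends only on $\cH$
and on the exponents $\gamma,\delta$.

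\subsection{Preliminary lemmas}

The first lemma is essentially in \cite{MPX,Fi}.

\begin{Lem}\label{partition}
Let $\delta>0$, $J=\lceil 2/\delta\rceil$, and let $n$ be large. Let $G$ be a
graph with at most $n$ vertices and non-negative vertex weights of total $\mu$,
and let $r\ge1$. Then $V(G)$ has a partition into connected \emph{cells} such
that:
\begin{enumerate}
\item each cell induces a graph of diameter at most $rn^{2\delta}$;
\item each ball of radius $r$ meets at most $J$ cells;
\item each cell $Y$ has a \emph{core} $Y^\circ$, empty or connected, such that
every vertex within distance $r$ of $Y^\circ$ lies in $Y$;
\item the vertices outside the cores have total weight at most
$2n^{-\delta}\mu$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take independent exponential variables $\xi_u$, $u\in V(G)$, of rate
$\beta=n^{-\delta}/2r$. Put $g_u(x)=d(u,x)-\xi_u$, and let $Y_u$ be the set of
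$x$ for which $u$ minimizes $g_u(x)$. Let $k(x)$ be the number of $u$ for which
$g_u(x)$ is within $2r$ of the minimum, and put
$Y_u^\circ=\{x\in Y_u:k(x)=1\}$.

A step along a geodesic towards $u$ decreases $g_u$ by $1$, and decreases any
other $g_v$ by at most $1$. So $Y_u$ and $Y_u^\circ$ contain every geodesic
from one of their vertices to $u$. For $x\in Y_u$ we have
$g_u(x)\le g_x(x)\le0$, so $d(u,x)\le\xi_u$. Every cell meeting the ball of
radius $r$ about $x$ is counted by $k(x)$. This gives (3).

We claim that $\Pr(k(x)>j)\le n^{-\delta j}$. Condition on the $(j+1)$st
smallest value $\lambda$ of $g_u(x)$, and on the set of $j$ vertices with
smaller values. For these vertices the differences $\lambda-g_u(x)$ are
independent. By lack of memory, each is at most $2r$ with probability at most
$2r\beta=n^{-\delta}$. The claim follows.

Thus (2) fails with probability at most $1/n$, and by Markov's inequality (4)
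fails with probability at most $1/2$. With probability at least $1-n^{-2}$ all
$\xi_u$ are at most $3\beta^{-1}\ln n$, which gives (1).
\end{proof}

We need a version in which balls are replaced by arbitrary connected sets.

\begin{Lem}\label{coarsen}
For every $\delta>0$ there is $J$ such that the following holds for large $n$.
Let $\cR$ be a family of connected sets in a graph $R$ with at most $n$
vertices. Then $V(R)$ has a partition into connected parts such that:
\begin{enumerate}
\item each member of $\cR$ meets at most $J$ parts;
\item two members meeting the same part are the first and last terms of a
sequence of at most $n^\delta$ members, in which consecutive terms intersect.
\end{enumerate}
\end{Lem}

\begin{proof}
We may delete the vertices and edges that lie in no member, and make the
deleted vertices into singleton parts. Put $\eta=\delta/5$ and $U_0=V(R)$.

Given $U_i$, let $\cR_i$ consist of the components of the graphs
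$R[A\cap U_i]$, $A\in\cR$. Let $I_i$ be the graph on $U_i$ in which two
vertices are adjacent if some member of $\cR_i$ contains both. Apply Lemma
\ref{partition} to $I_i$, with exponent $\eta$, unit weights and $r=3$. For
each non-empty core, call the union of the members of $\cR_i$ that meet it a
\emph{block of level $i$}. A block is connected in $R$, and has diameter at
most $3n^{2\eta}$ in $I_0$. Distinct cores are at distance more than $3$ in
$I_i$, so each member of $\cR_i$ meets at most one block of level $i$. Remove
these blocks from $U_i$ to get $U_{i+1}$. Since
$|U_{i+1}|\le2n^{-\eta}|U_i|$, we have $U_b=\emptyset$ for
$b=\lceil 3/\eta\rceil$.

Contract all blocks, of all levels, to get a graph $\bar R$. Let $d_i$ be the
largest diameter in $\bar R$ of the image of a member of $\cR_i$, with $d_b=0$.
A member $A$ of $\cR_i$ that meets no block of level $i$ belongs to
$\cR_{i+1}$. If $A$ meets such a block, each component of what remains of $A$
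belongs to $\cR_{i+1}$ and has a neighbour in that block. Hence
$d_i\le2d_{i+1}+2$, and $d_0\le2^{b+1}$.

Now apply Lemma \ref{partition} to $\bar R$, with exponent $\eta$ and
$r=2^{b+1}$, and take as parts the preimages of the cells. Then (1) holds with
$J=\lceil2/\eta\rceil$. Each part has diameter at most
$(rn^{2\eta}+1)(3n^{2\eta}+1)\le n^\delta-2$ in $I_0$, which gives (2).
\end{proof}

The next lemma takes us from fat minors to induced minors.

\begin{Lem}\label{induced}
Let $\gamma>0$ and let $n$ be large. Let $G$ be as in Theorem \ref{main}. Then
there are a graph $G^*$, with no induced minor $H^{(1)}$ for $H\in\cH$, and a
surjection $g:V(G)\to V(G^*)$ such that
$$\frac{d_G(x,y)}{Kn^{3\gamma}}-1\le d_{G^*}(g(x),g(y))\le
\left\lceil\frac{d_G(x,y)}K\right\rceil .$$
\end{Lem}

\begin{proof}
Apply Lemma \ref{partition} with exponent $\gamma$, $J=\lceil2/\gamma\rceil$
and $r=3J^2K$. Start with $A_Y=Y$ for each cell $Y$. As long as two sets
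$A_Y,A_{Y'}$ are disjoint and at distance at most $K$, add to $A_Y$ a shortest
path between them, including its end in $A_{Y'}$. Each pair of cells is treated
at most once, so the process stops.

Give a vertex of $A_Y$ depth $0$ in $A_Y$ if it lies in $Y$, and otherwise the
depth of the path that first put it in $A_Y$. The depth of a new path is one
more than the larger depth of its two ends, each in its own set. By induction,
every vertex of a path of depth $j$, added for the pair $Y,Y'$, is within $jK$
of both $Y$ and $Y'$. If $j>1$, this path meets a path of depth $j-1$.

So a path of depth $J^2$ would begin a chain of $J^2$ paths, added for distinct
pairs of cells. All these cells would meet one ball of radius $2J^2K$. That
ball meets at most $J$ cells, a contradiction. Therefore every final set $A_Y$
has diameter at most $rn^{2\gamma}+2J^2K\le Kn^{3\gamma}$.

Let $G^*$ be the intersection graph of the final sets, and let $g$ send the
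vertices of $Y$ to $A_Y$. Two of the sets either intersect or are at distance
more than $K$. This and the bound on diameters give the inequalities. Finally,
given the branch sets of an induced $H^{(1)}$ minor of $G^*$, the corresponding
unions of sets $A_Y$ show that $H$ is a $K$-fat minor of $G$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{Def}[Admissible pair]
For $X\subseteq V(G)$, let $G^X$ be obtained from $G$ by subdividing once every
edge that does not have both ends in $X$. The pair $(G,X)$ is
\emph{admissible} if $G^X$ has no induced minor $H^{(1)}$ with $H\in\cH$. A
\emph{terminal} is an edge with exactly one end in $X$. The \emph{size}
$\mu(G,X)$ is $|X|$ plus the number of terminals.
\end{Def}

If $(G,\emptyset)$ is admissible, then $G$ is $\cH$-free.

\begin{Def}[Resolution]
A \emph{$D$-resolution} of $(G,X)$ is an $\cH$-free graph $Q$ containing $G-X$,
together with connected sets $R_x$, $x\in X$, contained in
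$U=V(Q)\setminus V(G-X)$, such that $|U|\le|X|$ and:
\begin{enumerate}
\item[(R1)] $R_x$ meets $R_y$ if $xy$ is an edge of $G[X]$;
\item[(R2)] $v$ has a neighbour in $R_x$ if $vx$ is a terminal with $x\in X$;
\item[(R3)] $d_{G[X]}(x,y)\le D$ if $R_x$ meets $R_y$.
\end{enumerate}
\end{Def}

The following proposition describes one round of the construction.

\begin{Prop}\label{round}
Let $\gamma,\delta>0$, let $J$ be given by Lemma \ref{coarsen} for $\delta$,
and let $n$ be large. For every admissible $(G,X)$ with $|X|\le n$ there is an
admissible $(G',X')$ with $X'\subseteq X$ and
$$\mu(G',X')\le n^{-\gamma/2}\mu(G,X),$$
with the following property. If $(G',X')$ has a $D'$-resolution, then $(G,X)$
has an $n^\delta(D'+n^{2\gamma})$-resolution in which $|R_x|\le J$ for all $x$.
\end{Prop}

\begin{proof}
Give $x\in X$ weight $w(x)$ equal to $1$ plus the number of terminals at $x$.
Apply Lemma \ref{partition} to $G[X]$, with exponent $\gamma$ and $r=1$.

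Contract each cell that is a whole component of $G[X]$ to one vertex. Let
$\Gamma$ consist of $G-X$ together with these vertices and their edges. From
now on, the word cell refers to the other cells. Let $B$ be the set of their
vertices that lie outside the cores, so that $w(B)\le2n^{-\gamma}\mu(G,X)$. An
edge between two cells has both ends in $B$. In particular, every cell meets
$B$.
\smallskip

\textit{Step 1: discarding terminals.}
Add to $\Gamma$ an independent set $Z$ of new vertices, as follows. For each
non-empty core $Y^\circ$, add a vertex adjacent to the neighbours of $Y^\circ$
in $\Gamma$. For each terminal $vx$ with $x\in B$, add a pendant vertex
adjacent to $v$. Call the result $S$. Each $z\in Z$ is associated with a cell,
and $|Z|\le w(B)$.

The cores are connected and pairwise non-adjacent. So if $S_0$ is $S$ without
the added pendant vertices, then $S_0^{(1)}$ is an induced minor of $G^X$, and
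$S_0$ is $\cH$-free. Hence $S$ has no $K_t$ minor, where $t\ge3$ is at least
the order of a member of $\cH$. Theorem \ref{helly} gives a set $T$ of at most
$C_0w(B)$ $Z$-edges. For each edge in $T$, keep one terminal that gave rise to
it. Delete all other terminals at the cells.
\smallskip

\textit{Step 2: thinning the cells.}
For a cell $Y$, let $E_Y$ consist of $B\cap Y$ and the ends in $Y$ of the
terminals we kept, and put $e_Y=|E_Y|$. Choose a minimal connected set $W_Y$
with $E_Y\subseteq W_Y\subseteq Y$, and delete $Y\setminus W_Y$.

Let $\tau$ be a spanning tree of $G[W_Y]$. Its leaves lie in $E_Y$. Let $E'_Y$
consist of $E_Y$ and the vertices of degree at least $3$ in $\tau$. Then
$|E'_Y|\le2e_Y$, and $\tau-E_Y'$ consists of at most $2e_Y$ paths.

An internal vertex $v$ of one of these paths has degree $2$ in the current
graph. Indeed, it has no terminal and no neighbour in another cell. If $vu$
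were an edge of $G[W_Y]$ outside $\tau$, we could remove from $W_Y$ the vertex
that follows $v$ on the path of $\tau$ from $v$ to $u$, against minimality.

Whenever one of these paths has at least three internal vertices, contract them
to a single vertex, which we call a \emph{link} of $Y$. Let $G'$ be the
resulting graph. Let $X'$ consist of the vertices of the sets $W_Y$ that were
not contracted. Thus $G'-X'$ consists of $\Gamma$ and the links, and
$G'[X']=G[X']$.

The graph $(G')^{X'}$ is an induced minor of $G^X$. For this, note that a
terminal is deleted by deleting its subdividing vertex, and that the first and
last vertices contracted into a link can serve as the subdividing vertices of
its two edges. So $(G',X')$ is admissible. Each cell contributes at most
$10e_Y$ vertices to $X'$, and at most $4e_Y$ terminals at its links. Therefore
$$\mu(G',X')\le14(|B|+|T|)+|T|\le(14+15C_0)\,w(B)\le n^{-\gamma/2}\mu(G,X).$$

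\textit{Step 3: putting the terminals back.}
Let $Q'$, with sets $R'_x\subseteq U'$, be a $D'$-resolution of $(G',X')$. Let
$R$ be the subgraph of $Q'$ induced by $U'$ and the links. It has at most
$|X|\le n$ vertices. For a cell $Y$, let $R_Y$ be the union of the links of $Y$
and the sets $R'_x$, $x\in X'\cap Y$. This set is connected, by (R1) and (R2).
If two cells $Y,Y'$ are adjacent, then $R_Y$ meets $R_{Y'}$, since
$B\subseteq X'$. If $R_Y$ meets $R_{Y'}$, then $d_{G[X]}(Y,Y')\le D'$ by (R3).

Apply Lemma \ref{coarsen} to $R$ and the sets $R_Y$, and contract the parts to
get $\bar R$. The image $\bar R_Y$ of $R_Y$ is connected and has at most $J$
vertices. Consider the $J$-context $\bar R$ in which the list of $z$ is
$\bar R_Y$, for the cell $Y$ associated with $z$. By (R2), we can place $T$ so
as to obtain a minor of $Q'$. So $T$ is placeable, and by Theorem \ref{helly}
the set of all $Z$-edges is placeable. Let $Q$ be the resulting $\cH$-free
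graph. It consists of $\Gamma$, $\bar R$ and the placed edges.

For $x$ in a cell $Y$, put $R_x=\bar R_Y$. For $x$ in a contracted component of
$G[X]$, let $R_x$ consist of the corresponding vertex of $\Gamma$. Then (R1)
and (R2) hold. We have $|U|\le|X|$, because $|U'|\le|X'|$ and the links and
contracted components come from disjoint subsets of $X\setminus X'$.

If $\bar R_Y$ meets $\bar R_{Y'}$, then $Y$ and $Y'$ are joined by a sequence
of at most $n^\delta$ cells, with consecutive cells within distance $D'$. Each
cell, and each contracted component, has diameter at most $n^{2\gamma}$. So
(R3) holds with $D=n^\delta(D'+n^{2\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For bounded $n$ we can take $Q$ to be a point, so let $n$ be large. Put
$$\gamma=\eps/10,\qquad s=\lfloor2/\gamma\rfloor+1,\qquad\delta=\gamma/s.$$
Take $G^*$ and $g$ from Lemma \ref{induced}. The pair $(G^*,V(G^*))$ is
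admissible and has size at most $n$. After $s$ applications of Proposition
\ref{round} we reach a pair of size less than $1$. Its set $X$ is empty, so its
graph is a $0$-resolution of it. Going back through the rounds, we obtain a
$D$-resolution $Q$ of $(G^*,V(G^*))$ with
$$D\le s\,n^{s\delta+2\gamma}=s\,n^{3\gamma},$$
in which every $R_x$ has at most $J$ vertices.

Delete the vertices and edges of $Q$ that lie in no $R_x$, and choose
$p(x)\in R_x$. Every vertex of $Q$ is within distance $J$ of the image of $p$.
By (R1), $d_Q(p(x),p(y))\le2J\,d_{G^*}(x,y)$. Conversely, each edge of a
geodesic from $p(x)$ to $p(y)$ lies in some $R_u$, so (R3) gives
$$d_{G^*}(x,y)\le D\,\bigl(d_Q(p(x),p(y))+1\bigr).$$
Since $6\gamma<\eps$, the map $f=p\circ g$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spaces}]
Let $d$ be the metric of the space. Form a graph $G$ on the centres of the
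balls by joining two centres at distance at most $3K$. For centres $x,y$ we
have $d(x,y)\le3Kd_G(x,y)$ and $d_G(x,y)\le d(x,y)/K+1$. Replacing edges by
geodesics turns a $5$-fat minor of $G$ into a $K$-fat minor of the space. Apply
Theorem \ref{main} to $G$, and rescale $Q$ by $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{width}]
Suppose that $H$ is a $K$-fat minor of $G$ with $K>w_\cC(G)$, and take $Q\in\cC$
and sets $R_x$ attaining the width. The sets $\bigcup_{x\in B_o}R_x$ are
connected. Two of them meet if they correspond to an edge and one of its ends,
and are disjoint otherwise. So $H$ is a minor of $Q$ and lies in $\cC$. This
proves the first inequality.

For the second, apply Theorem \ref{main} to the excluded minors of $\cC$ with
$K=\kappa_\cC(G)+1$, and let $R_x$ be the ball of radius $C$ about $f(x)$.
\end{proof}

\section{Proof of the Helly-type theorem}\label{sec-helly}

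Fix $\cH$, $t$ and $J$. In this section, \emph{bounded} means bounded in terms
of these. Graphs denoted by $S$ have no $K_t$ minor and come with an
independent set $Z$.

We enumerate the list of $z$ as $\ell(z,1),\dots,\ell(z,J)$, allowing
repetitions. A placement is then a map $\pi$ from $Z$-edges to
$\{1,\dots,J\}$. We write $S(\pi)$ for the graph it produces in a given
context. A context \emph{solves} $S$ if the set of all $Z$-edges is placeable
in it.

\subsection{Irreducible graphs}

A \emph{$Z$-minor} of $S$ is obtained by deleting edges, deleting vertices
outside $Z$, and contracting edges that are not $Z$-edges. Call $S$
\emph{irreducible} if for every proper $Z$-minor $S'$ some context solves $S'$
but not $S$. We will show that irreducible graphs have $O(|Z|)$ vertices.

A \emph{rooted graph} $F$ has a sequence of distinct vertices called roots.
Given a graph $M$ and a map from the roots to $V(M)$, not necessarily
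injective, let $F\oplus M$ be obtained by identifying each root with its image.
Two rooted graphs $F,F'$ with $k$ roots are \emph{equivalent} if, for every $M$
and every such map, $F\oplus M$ and $F'\oplus M$ are both $\cH$-free or both
not. There are finitely many equivalence classes for each $k$. Indeed, by
restricting branch sets to $F$, one sees that $H$ is a minor of $F\oplus M$ if
and only if it is a minor of $F_0\oplus M$ for some rooted minor $F_0$ of $F$
with at most $k+|V(H)|$ vertices.

A \emph{piece} of $S$ is a subgraph $F$ with a sequence of \emph{attachments}.
These must include every vertex of $F$ that lies in $Z$ or is incident with an
edge outside $F$. Given a placement $\pi$ of the $Z$-edges of $F$, replace each
attachment $z\in Z$ by $J$ vertices $(z,j)$, and move the end $z$ of each edge
$vz$ to $(z,\pi(vz))$. This gives a rooted graph $F(\pi)$, whose roots are the
new vertices and the other attachments. Its equivalence class is the
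\emph{type} of $F$ under $\pi$.

The \emph{profile} of $F$ records which terms of the sequence of attachments
lie in $Z$, and the set of types of $F$ under all placements. There are
finitely many profiles with a given number of attachments. Replacing a piece by
another with the same profile does not change which contexts solve $S$.

We use the labelled form of the graph minor theorem; see also \cite{PTW}.

\begin{Thm}[\cite{RS23}]\label{wqo}
In every infinite sequence of graphs whose vertices are labelled from a fixed
finite set, some graph is a minor of a later one in such a way that the branch
set of each vertex contains a vertex with the same label.
\end{Thm}

For $B\subseteq V(S)\setminus Z$, let $\bd B$ be the set of vertices outside
$B$ with a neighbour in $B$. For real $k\ge0$, let $\varphi(k)$ be the supremum
of $|B|$ over all irreducible $S$ and all such $B$ with $|\bd B|\le k$.

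\begin{Lem}\label{finite}
$\varphi(k)$ is finite.
\end{Lem}

\begin{proof}
Otherwise there are irreducible $S_i$ and sets $B_i$ with $|\bd B_i|\le k$ and
$|B_i|$ strictly increasing. Let $F_i$ be the piece with vertex set
$B_i\cup\bd B_i$ and attachments $\bd B_i$, whose edges are those with an end
in $B_i$. We may assume that all $F_i$ have the same profile.

Remove from $F_i$ its attachments in $Z$. Label each remaining vertex by the
positions of the removed attachments adjacent to it, and also by its own
position if it is an attachment. By Theorem \ref{wqo}, there are $i<j$ such
that $F_i$ is obtained from $F_j$ by $Z$-minor operations that preserve the
attachments. Performing these in $S_j$ gives a proper $Z$-minor in which $F_j$
is replaced by $F_i$. This contradicts the irreducibility of $S_j$.
\end{proof}

\subsection{Flat walls}

We use the standard notions of a wall, its height, its subwalls and its
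perimeter, as in \cite{SST}.

\begin{Def}[Flat wall]
A \emph{flat $r$-wall} in a graph $G$ consists of the following. There is a
family of edge-disjoint subgraphs $F$, called \emph{flaps}, each with a
\emph{base} $\bd F\subseteq V(F)$ of one, two or three vertices. Vertices in
bases are \emph{ground vertices}. The bipartite incidence graph $P$ of flaps
and ground vertices is drawn in the plane, and contains a wall $W$ of height at
least $r$, drawn inside its perimeter. Moreover:
\begin{enumerate}
\item[(F1)] a vertex of $F-\bd F$ lies in no other flap and has all its edges
in $F$, and a ground vertex strictly inside the perimeter has all its edges in
flaps;
\item[(F2)] any two vertices of $\bd F$ are joined by a path in $F$ avoiding
the rest of $\bd F$;
\item[(F3)] for each flap $F$, there are $|\bd F|$ disjoint paths in $P$ from
$\bd F$ to vertices on or outside the perimeter.
\end{enumerate}
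\end{Def}

A subwall of $W$, with the flaps drawn on or inside its perimeter, is again a
flat wall.

\begin{Thm}[Flat wall theorem]\label{flat}
There are $a,c_0$, depending only on $t$, such that every graph $G$ with no
$K_t$ minor and tree-width at least $c_0r$, where $r\ge3$, has a set $A$ of at
most $a$ vertices for which $G-A$ has a flat $r$-wall.
\end{Thm}

This is the theorem of \cite{RS13}, with the linear dependence on $r$ from
\cite{DH,KTW}, in the form given by Sau, Stamoulis and Thilikos \cite{SST}. In
their terms, we take a regular flatness pair and $P$ is its leveling.
Properties (F2) and (F3) come from the tightness of the rendition, and $W$
exists because regular pairs are well-aligned \cite[Section 3.4]{SST}.

A \emph{linkage} is a family of disjoint paths. Suppose that we replace some
flaps by their stars in $P$. A linkage with no end in $F-\bd F$ uses the edges
of at most one path in $F$, which joins two base vertices. So a linkage with no
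end in any of the removed sets $F-\bd F$ \emph{projects} to a linkage of the
new graph with the same ends. Conversely, by (F2), disjoint connected subgraphs
of the new graph \emph{lift} to disjoint connected subgraphs of the old one. A
lift contains the same ground vertices, and uses a replaced flap only if its
star was used.

A \emph{railed annulus} in a plane graph consists of disjoint nested cycles
$C_1,\dots,C_N$, with $C_1$ innermost, and disjoint paths called \emph{rails}.
The rails lie in the closed annulus between $C_1$ and $C_N$, and each meets the
cycles in order, every cycle in a non-empty path. We use the combing theorem of
Golovach, Stamoulis and Thilikos.

\begin{Thm}[\cite{GST1,GST2}]\label{comb}
For every $k$ there is $k'$ such that the following holds for all odd $s$.
Suppose that a subgraph of $G$ is drawn in a disc bounded by a cycle, and that
the rest of $G$ attaches only to this cycle. Suppose that this subgraph has a
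railed annulus with at least $k'+s$ cycles and at least $k'$ rails, occupying a
closed annulus $\Delta$. Let $L$ be a linkage in $G$ with at most $k$ paths and
no end in $\Delta$. Then there is a linkage $L'$ joining the same pairs of ends
such that $L'\setminus\Delta\subseteq L\setminus\Delta$, and the part of $L'$
in the annulus spanned by $s$ consecutive middle cycles is contained in at most
$k'$ rails.
\end{Thm}

In the next lemma the flaps avoid $Z$, but they may send many $Z$-edges to $A$.
This is why the usual irrelevant vertex theorem does not apply directly.

\begin{Lem}\label{wall}
There is $r$ such that, if $S$ is irreducible and $|A|\le a$, then every flat
$r$-wall in $S-A$ has a flap meeting $Z$.
\end{Lem}

\begin{proof}
Suppose that no flap meets $Z$. We will use bounded numbers $q$ and $b$, whose
required sizes are found in Steps 3 and 4, and we take $r$ large in terms of
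these. We find an edge whose deletion contradicts irreducibility.

For each ground vertex $x$ strictly inside the perimeter, add a \emph{trivial}
flap with vertex set and base $\{x\}$, drawn next to $x$. It satisfies (F3). A
trivial flap \emph{owns} its vertex, and any other flap $F$ owns the vertices
of $F-\bd F$. Let $F^+$ consist of $F$, $A$, and the edges between $A$ and the
vertices owned by $F$. We regard $F^+$ as a piece whose attachments are
$\bd F$, in clockwise order around $F$ in $P$, followed by $A$ in a fixed
order. These pieces are edge-disjoint. By the type and profile of $F$ we mean
those of $F^+$. There are at most $p$ types and at most $p$ profiles, with $p$
bounded.
\smallskip

\textit{Step 1: choosing the edge.}
Put $N=b^{p+1}+1$. For each $h$ there is $h'$ such that a wall of height $h'$
contains, strictly inside its perimeter, a railed annulus with $N$ cycles and
$q$ rails that has a subwall of height $h$ strictly between any two consecutive
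cycles, and another strictly inside $C_1$. Put $h_0=3$, $h_{i+1}=h_i'$ and
$r=h_{p+1}$.

The \emph{palette} of a subwall is the set of profiles of the flaps strictly
inside its perimeter. Start with a wall of height $h_{p+1}$. As long as the
current wall, of height $h_i$, has a subwall of height $h_{i-1}$ with a smaller
palette, pass to that subwall. This happens at most $p$ times. In the last wall
take a railed annulus as above. Its $i$th \emph{ring} consists of the flaps
strictly inside $C_{i+1}$ but not strictly inside $C_i$. Every profile that
occurs inside $C_N$ occurs in every ring.

Let $e$ be an edge of a flap strictly inside $C_1$. It is not a $Z$-edge. Since
$S$ is irreducible, some context solves $S-e$ but not $S$. Fix this context,
and a placement $\pi$ such that $S(\pi)-e$ is $\cH$-free.
\smallskip

\textit{Step 2: changing the placement.}
Divide the rings into $b$ equal intervals. If one interval has a smaller set of
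types under $\pi$ than their union, pass to it and repeat. This happens at most
$p$ times. We end with $b$ consecutive intervals, all with the same set $\Pi$
of types. Keep only the cycles that bound these intervals, and rename them
$C_1,\dots,C_{b+1}$. Now the set of types in each ring is exactly $\Pi$.

The profile of any flap $F$ strictly inside $C_1$ occurs in a ring, so it
contains a type in $\Pi$. Change $\pi$ on the $Z$-edges of $F^+$ so that $F$
has such a type. Doing this for all these flaps gives a placement $\pi^*$ under
which every flap strictly inside $C_{b+1}$ has its type in $\Pi$. From now on
$F^+$ stands for $F^+(\pi^*)$, or for its image in $G^*=S(\pi^*)$.

The context does not solve $S$, so $G^*$ has a minor in $\cH$. We will find
such a minor using no edge of $F^+$ for any $F$ strictly inside $C_1$. It is
then a minor of $S(\pi)-e$, which is the desired contradiction.
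\smallskip

\textit{Step 3: combing.}
There is a subgraph $M$ of $G^*$ that subdivides a graph $H'$ of bounded size
with a minor in $\cH$. Let $A^*$ consist of $A\setminus Z$ and the lists of the
vertices in $A\cap Z$. Call a vertex of $M$ \emph{special} if it is a vertex of
$H'$ or lies in $A^*$. Call a flap \emph{inner} if it is drawn on or inside
$C_{b+1}$. An inner flap $F$ is \emph{special} if it owns a special vertex, or
if $F^+$ contains an edge of $M$ incident with a special vertex. There are
boundedly many special vertices and special flaps.

Let $M_0$ be the subgraph formed by the special vertices, the edges of $M$
incident with them, and the edges of $M$ in $F^+$ for special $F$. The
remaining edges of $M$ form a linkage $L$ that avoids $A^*$ and meets $M_0$
exactly in its ends. Each end is incident with exactly one edge of $M_0$, and
is either a neighbour of a special vertex or a base vertex of a special flap.
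So $L$ has at most $k$ paths, with $k$ bounded. If we replace each path of $L$
by one edge, we obtain a subdivision $M_1$ of $H'$.

Delete $A^*$ from $G^*$, and replace the inner flaps by their stars. No end of
$L$ lies in $F-\bd F$ for an inner flap $F$. So $L$ projects to a linkage of
this graph, which we still call $L$. It avoids the vertices of $P$ that
represent special flaps.

Every ground vertex of $M_0$ strictly inside $C_{b+1}$ is in the base of a
special flap. Let $s$ be a large odd number, to be fixed in Step 4. If $b$ is
large enough, there are $k'+s$ consecutive cycles, not including $C_{b+1}$,
whose closed annulus $\Delta$ contains no special flap and no base vertex of
one. Then $\Delta$ avoids $M_0$. For $q\ge k'$, Theorem \ref{comb} gives a
linkage $L'$, and an annulus $\Delta'$ spanned by $s$ cycles in which $L'$ lies
on at most $k'$ rails. The linkage $L'$ still avoids the special flaps, and
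meets $M_0$ only in its ends.

Between the two outermost cycles of $\Delta'$, draw a simple closed curve
$\omega$ that crosses each rail once, in the interior of an edge. It meets $L'$
in at most $k'$ points, all on rails. Let $D$ be the disc it bounds, and let
$F_1,\dots,F_u$ be the special flaps in $D$. Their types lie in $\Pi$.

A \emph{port} is a pair $(F_i,x)$ with $x\in\bd F_i$, such that either $F_i^+$
contains an edge of $M$ at $x$, or $F_i$ is trivial and $x$ is special. Every
ground vertex of $M_0$ in $D$ belongs to a port. An end of $L'$ in $D$ belongs
to exactly one.

Let $\Sigma$ be the plane graph in $D$ consisting of $L'\cap D$, the vertices
$F_i$, and the edges $F_ix$ of $P$ for all ports $(F_i,x)$. After suppressing
the internal vertices of the paths of $L'\cap D$, it has bounded size. A
component of $\Sigma-\{F_1,\dots,F_u\}$ is either a single vertex of $M_0$ or a
path of $L'\cap D$.
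\smallskip

\textit{Step 4: copying $\Sigma$ into the annulus.}
We will find flaps $F_i'$ in $\Delta'$, with disjoint bases, such that $F_i'$
has the same type as $F_i$. The order of the attachments matches $\bd F_i$ with
$\bd F'_i$, so each port corresponds to a base vertex of some $F_i'$. We will
also find disjoint connected subgraphs $X'$ of $P$ in $D\cap\Delta'$, one for
each component $X$ of $\Sigma-\{F_1,\dots,F_u\}$, such that:
\begin{itemize}
\item $X'$ contains the base vertices that correspond to the ports of $X$, and
the inner ends of the rail edges on which $X$ meets $\omega$;
\item $X'$ contains no $F_i'$, and no other base vertex of any $F_i'$.
\end{itemize}

Remove from $D$ a point not on $\Sigma$, and view the rest as a vertical
cylinder with $\omega$ on top, oriented like $\Delta'$. Prescribe for each
$F_i$ a linear order of its edges in $\Sigma$ that is a cyclic shift of their
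clockwise order. By an isotopy fixing $\omega$, we can arrange that $\Sigma$
consists of descending \emph{strands}, interrupted by finitely many
\emph{events} at different heights. The events are of two kinds:
\begin{enumerate}
\item[(i)] at a point of some component $X$, some consecutive strands end and
some begin;
\item[(ii)] some consecutive strands end at $F_i$, arriving from left to right
in the prescribed order, and none begin.
\end{enumerate}
Local extrema count as events of kind (i). We can also arrange that
$F_1,\dots,F_u$ occur in this order from the top. Up to homeomorphism there are
boundedly many possibilities for $\Sigma$ and the prescribed orders. So the
number of events, and the number of strands at any height, can be kept below a
bounded number $m$. We take $q\ge\max(k',2m+8)$.

Every ring contains every type in $\Pi$. So we can choose the $F'_i$ in rings
of $\Delta'$, in order from the outside in, with as many cycles as we wish
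between them and at both ends of $\Delta'$.

The flap $F_i'$ lies in a closed region bounded by two consecutive cycles and
two consecutive rails. Surround this region by three disjoint nested cycles
$O_1,O_2,O_3$, each formed from the next two cycles and the next two rails. Put
$d=|\bd F_i'|$. Choose $d$ rails that cross the top sides of $O_3,O_2,O_1$, and
call their first vertices on $O_3$, coming from above, \emph{sinks}.

In the disc bounded by $O_3$ there are $d$ disjoint paths from $\bd F_i'$ to
the sinks that avoid the vertex $F_i'$. To see this, take a set of fewer than
$d$ vertices. It misses one of the paths given by (F3), one of the cycles
$O_1,O_2,O_3$, and one of the $d$ rails. These three contain a path of the
required kind, so Menger's theorem applies. Call the $d$ paths \emph{legs}. By
planarity, their order from left to right at the sinks is a cyclic shift of the
clockwise order at $F_i'$. We use it to prescribe the order at $F_i$.

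Now copy the events from the top down, running the strands along distinct rails
and starting from the rail edges where $L'$ crosses $\omega$. Using one cycle,
we can move a strand to a neighbouring free rail. So within a bounded number of
cycles we can move the strands to any rails in the same cyclic order.

For an event of kind (i), bring the strands concerned to an interval of rails
free of other strands. Join them along a subpath of a cycle, and start the new
strands from that subpath. For the event at $F_i$, bring its strands to the
sinks of the corresponding legs and follow these legs. Keep all other strands
on rails that miss the disc bounded by $O_3$.

Each event needs boundedly many cycles. This determines the spacing of the
$F_i'$, and hence $s$ and $b$. We have obtained the subgraphs $X'$.
\smallskip

\textit{Step 5: the new minor.}
Remove from $M_1$ the edges in each $F_i^+$ and the vertices of each
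$F_i-\bd F_i$. In their place glue a copy of the whole of $F_i^+$, along $A^*$
and along the vertices of its ports. Its other base vertices are glued to new
isolated vertices. The resulting graph contains $M_1$, so it has a minor in
$\cH$. Replace these copies, one at a time, by copies of the equivalent rooted
graphs $(F_i')^+$. We obtain a graph $M_2$ that still has a minor in $\cH$.

The graph $M_2$ is a minor of $G^*$. To see this, take $A^*$, the graphs
$(F'_i)^+$, and the part of $M_0$ not removed above, except its vertices in
$D$. Add the lift of the union of the subgraphs $X'$ with the part of $L'$
outside $D$. If $X$ is a single vertex of $M_0$, contract the lift of $X'$ to
represent that vertex. Each path of $L'$ is represented by a path between the
two distinct vertices that now represent its ends, obtained by joining its
portions outside $D$ through the appropriate $X'$. These paths are disjoint,
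and we shorten each of them to one edge. This gives $M_2$.

We have used no edge of $F^+$ for a flap $F$ strictly inside $C_1$. As
explained in Step 2, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{helly}}

\begin{Lem}\label{linear}
There is $C_1$ such that $\varphi(k)\le C_1k$ for all $k\ge1$.
\end{Lem}

\begin{proof}
Let $S$ be irreducible, and let $B\subseteq V(S)\setminus Z$ have
$|\bd B|\le k$. We claim that $S'=S[B\cup\bd B]$ has tree-width at most
$c\sqrt k-1$, for a bounded $c$.

Otherwise, with $c$ large, Theorem \ref{flat} gives a flat wall in $S'-A$ so
high that it has more than $k$ subwalls of height at least $r$, such that flaps
of different subwalls are disjoint. Here $r$ is from Lemma \ref{wall}. The
flaps of one of these subwalls avoid $\bd B$, and so lie in $B$. This subwall
is a flat wall in $S-A$ with no flap meeting $Z$, contrary to Lemma \ref{wall}.

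It follows that $S'$ has a separation $(V_1,V_2)$ of order at most $c\sqrt k$
such that each of $V_1\setminus V_2$ and $V_2\setminus V_1$ contains at most
$2k/3$ vertices of $\bd B$. Choose upper bounds $k_1,k_2\in[k/3,2k/3]$ for
these two numbers, with $k_1+k_2=k$. Considering the sets $B\setminus V_2$ and
$B\setminus V_1$, we get
$$|B|\le\varphi(k_1+c\sqrt k)+\varphi(k_2+c\sqrt k)+c\sqrt k.$$

Choose $k_0$ such that $k-10c\sqrt k\ge1$ for $k\ge k_0/3$, and
$2k/3+c\sqrt k\le k-1$ for $k\ge k_0$. Put $C_1=\max(1,\varphi(k_0))$, which is
finite by Lemma \ref{finite}. We show by induction that
$\varphi(k)\le C_1(k-10c\sqrt k)$ for $k\ge k_0/3$. This is clear for
$k\le k_0$. For larger $k$ we have $\sqrt{k_1}+\sqrt{k_2}\ge1.3\sqrt k$, so
$$|B|\le C_1\bigl(k+2c\sqrt k-13c\sqrt k\bigr)+c\sqrt k
\le C_1(k-10c\sqrt k).$$
For $k\le k_0/3$ we have $\varphi(k)\le C_1$, and the lemma follows.
\end{proof}

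\begin{proof}[Proof of Theorem \ref{helly}]
We may assume that $Z\ne\emptyset$. Choose a minimal $Z$-minor $S'$ of $S$ such
that every context solving $S'$ solves $S$. Then $S'$ is irreducible. By Lemma
\ref{linear}, applied to $V(S')\setminus Z$, it has at most $(C_1+1)|Z|$
vertices. Graphs with no $K_t$ minor have bounded average degree, so $S'$ has
at most $C_0|Z|$ edges, with $C_0$ bounded.

For each $Z$-edge of $S'$, choose a $Z$-edge of $S$ from which it arises, and
let $T$ be the set of chosen edges. A placement of $T$ induces a placement of
all $Z$-edges of $S'$, and the graph produced by the second is a minor of the
graph produced by the first. So a context in which $T$ is placeable solves
$S'$, and therefore solves $S$.
\end{proof}

\end{document}
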